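\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\alph*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Complementarity systems in function space and their solution\\ by a Newton method with a universal linear rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
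\maketitle

\begin{abstract}
We present a Newton-type active set method for the obstacle problem and, more generally, for linear complementarity systems whose operator obeys a maximum principle. Each iteration solves one linear equation and reduces a pointwise error bound by the factor $3/4$. The method works in function space, where the multipliers are measures. The rate is global, needs no strict complementarity, and does not depend on the operator, the obstacle, or a mesh. In particular, a linear complementarity problem with an M-matrix of any size is solved to accuracy $\eps$ by $\OO(\log(1/\eps))$ linear systems. We prove that this order is optimal among all methods which treat the complementarity conditions componentwise. As a consequence, the local superlinear convergence of Newton methods for the M-stationarity system of a mathematical program with complementarity constraints does not carry over to Hilbert spaces. For strongly monotone problems without a maximum principle, $\OO(\log^2(1/\eps))$ rounds of linear solves suffice.
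\end{abstract}

\section{Introduction}

Our subject is the complementarity system
\begin{equation}\label{eq:CS}\tag{CS}
Ay-f=\lambda,\qquad y\ge\psi,\qquad \lambda\ge0,\qquad \dual{\lambda}{y-\psi}=0,
\end{equation}
where $V$ is a Hilbert space of functions and $A\colon V\to V^*$ is a coercive linear operator obeying a maximum principle. The model case is the obstacle problem, with $V=H_0^1(\Omega)$ and $A=-\Delta$. For $V=\R^n$, one obtains the linear complementarity problem with an M-matrix, which also describes the optimal stopping of Markov chains. Systems of this type are the constraints of the most prominent infinite-dimensional \emph{mathematical programs with complementarity constraints} (MPCCs).

Harder, Mehlitz, and Wachsmuth \cite{HMW} expressed the M-stationarity conditions of a finite-dimensional MPCC by discontinuous equations. They proved that the associated Newton method, which is an active set strategy, converges locally superlinearly under a linear independence condition (MPCC-LICQ) and a strong second-order condition (MPCC-SSOC). Their largest test problem is a discretized control problem governed by \eqref{eq:CS}, and they close by asking how much of their theory survives in infinite dimensions. This question is a serious one even for the constraint \eqref{eq:CS} alone. To our knowledge, no method for the obstacle problem with \emph{linear} subproblems has been shown to converge even linearly at a mesh-independent rate.

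Let us review what is available. For M-matrices of order $n$, active set methods terminate after $\OO(n)$ linear solves, see \cite{BMZ,Chandrasekaran}. Their superlinear convergence in function space relies on multipliers which are functions and on a norm gap, see \cite{HIK,Ulbrich}. This structure is absent in \eqref{eq:CS}, and the iteration numbers grow under mesh refinement. Path-following methods \cite{HK} and the proximal Galerkin method \cite{KS} replace \eqref{eq:CS} by a sequence of nonlinear equations, each of which has to be solved by an inner iteration. The Newton method in \cite{CW} solves an obstacle problem in every step. The known global rates of multigrid methods depend on the number of levels, see \cite{GK,Tai}. Interior point methods need $\OO(\sqrt n\log(1/\eps))$ linear solves \cite{KMY}, and Vladu \cite{Vladu} reduced $\sqrt n$ to $n^{1/3}$, up to logarithms, for symmetric M-matrices. For graph Laplacians, Chen, Peng, and Wang \cite{CPW} obtained a sequential algorithm of nearly linear running time by combinatorial techniques.

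In this paper, we determine the order of convergence which Newton-type methods can guarantee for \eqref{eq:CS}. It is exactly linear. For the positive part, we apply Newton's method to the equation $(y-\psi)\lambda=0$ after rounding the slack $y-\psi$ down to either zero or a threshold. This discontinuous modification makes the full step feasible. The iterates $y_k$ and the solution $\bar y$ then satisfy
\[
0\le y_k-\bar y\le (3/4)^k\,\varphi,
\]
where $\varphi$ is computed from the starting point, and the convergence is linear in $V$ as well, see Theorem~\ref{thm:main}. No regularity of the obstacle, the multiplier, or the free boundary is needed, and $A$ need not be symmetric. For matrices, this removes the factor $n^{1/3}$ from the number of linear solves.

For the negative part, we consider all methods which build their linear systems from $A$ and componentwise operations. None of them can guarantee an error below $\frac12 36^{-k}$ after $k$ steps, see Theorem~\ref{thm:lower}. We deduce that the local convergence theorem of \cite{HMW} is false in $\ell^2$, however the complementarity conditions are reformulated componentwise. Our positive results concern complementarity systems. We do not claim a rate for the full M-stationarity system of a nonconvex control problem.

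The paper proceeds as follows. Section~\ref{sec:prelim} fixes the setting. The Newton step is constructed in Section~\ref{sec:step}, and the resulting method is analyzed in Section~\ref{sec:conv}. Section~\ref{sec:lower} contains the lower bound and its consequence for MPCCs. In Section~\ref{sec:beyond}, we dispense with the maximum principle at the price of a second logarithm. Applications follow in Section~\ref{sec:appl}, and Section~\ref{sec:concl} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and function spaces}

We write $v^+:=\max(v,0)$ and $v^-:=(-v)^+$, and $\one$ is the all-ones vector. Throughout, $V$ is the domain of a regular symmetric Dirichlet form on a locally compact separable metric space $\Omega$. It carries its usual Hilbert norm or an equivalent one, denoted by $\norm\cdot$. The abbreviation q.e.\ means ``outside a set of capacity zero''. We need the following facts from \cite[Sections~1.4, 2.1, and 2.2]{FOT}.
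\begin{enumerate}[label=(V\arabic*)]
\item $V$ is a vector lattice. Its elements have quasi-continuous Borel representatives, which are unique q.e. We always use these, and inequalities between functions are understood q.e.
\item Every convergent sequence in $V$ has a subsequence which converges q.e.\ to the same limit.
\item Let $\lambda\in V^*$ satisfy $\dual\lambda v\ge0$ for all $v\ge0$, which we write as $\lambda\ge0$. Then $\lambda$ is a Radon measure which vanishes on sets of capacity zero, $V\subset L^1(\lambda)$, and $\dual\lambda v=\int v\dd\lambda$ for all $v\in V$.
\end{enumerate}
For $V=\R^n$ or $V=\ell^2$, the set $\Omega$ is the index set and these facts are trivial.

\subsection{Complementarity systems}

Let $A\colon V\to V^*$ be linear and bounded. We assume that, with some $\alpha>0$,
\begin{equation}\label{eq:A}
\forall v\in V\colon\qquad \dual{Av}{v}\ge\alpha\norm v^2,\qquad \dual{Av^-}{v^+}\le0 .
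\end{equation}
Let $f\in V^*$, and let $\psi\colon\Omega\to[-\infty,\infty)$ be a Borel function such that $K:=\{v\in V\mid v\ge\psi\}$ is nonempty. This set is convex, and it is closed by (V2). As usual, \eqref{eq:CS} is understood as the variational inequality
\begin{equation}\label{eq:VI}
\bar y\in K,\qquad \dual{A\bar y-f}{v-\bar y}\ge0\quad\forall v\in K.
\end{equation}
It has a unique solution $\bar y=S(f)$, and $S$ is Lipschitz continuous with constant $1/\alpha$, see \cite[Theorem~II.2.1]{KinSta}. We set $\bar\lambda:=A\bar y-f$.

\begin{example}\label{ex:setting}
Condition \eqref{eq:A} holds for every coercive second-order operator in divergence form with bounded coefficients on $H_0^1(\Omega)$, and for the fractional Laplacian on a bounded domain. Thin obstacles are included since $\psi$ may take the value $-\infty$.

In $\R^n$, we cover every nonsingular M-matrix, i.e., every matrix with nonpositive off-diagonal entries and a nonnegative inverse. Indeed, such a matrix becomes coercive after multiplying its rows by suitable positive numbers, see \cite[Theorem~6.2.3]{BP}. Scaling the rows of $A$ and $f$ in this way changes neither $\bar y$ nor the iterates $y_k$ constructed below.
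\end{example}

\begin{definition}
A function $y\in V$ is \emph{admissible} if $y\ge\psi$ and $Ay-f\ge0$.
\end{definition}

The following comparison results are well known.

\begin{lemma}\label{lem:comparison}\hfill
\begin{enumerate}
\item Each $\zeta\in V$ satisfies $\dual{A\zeta}{\zeta^+}\ge\alpha\norm{\zeta^+}^2$. Hence, $\dual{A\zeta}{\zeta^+}\le0$ implies $\zeta\le0$, and $Av\ge0$ implies $v\ge0$.
\item The solution $\bar y$ is admissible, and $\bar y\le y$ for every admissible $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows by inserting $\zeta=\zeta^+-\zeta^-$ and using \eqref{eq:A}. Testing \eqref{eq:VI} with functions $v\ge\bar y$ gives $\bar\lambda\ge0$. For admissible $y$, set $\zeta:=\bar y-y$. Then $\bar y-\zeta^+=\min(\bar y,y)\in K$, so that $\dual{\bar\lambda}{\zeta^+}\le0$. Thus, $\dual{A\zeta}{\zeta^+}=\dual{\bar\lambda-(Ay-f)}{\zeta^+}\le0$, and (a) applies.
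\end{proof}

\section{A Newton step with discontinuous slack}\label{sec:step}

\subsection{Motivation}

Let $y$ be admissible, with slack $s:=y-\psi$ and multiplier $\lambda:=Ay-f$. Formally, Newton's method for $(y-\psi)(Ay-f)=0$ produces the new iterate $y-z$, where
\begin{equation}\label{eq:formal}
s\,Az+\lambda\,z=s\,\lambda .
\end{equation}
This is the affine scaling direction of interior point methods, see \cite{MAR}. In general, $y-z$ is not admissible, and the necessary damping depends on the dimension.

We choose a threshold $\sigma\in V$ with $A\sigma\ge0$, and we replace $s$ in \eqref{eq:formal} by $\sigma$ where $s>\sigma$ and by $0$ elsewhere. Keeping $y$ fixed wherever the new slack vanishes, we arrive at
\begin{equation}\label{eq:strong}
Az+\frac{\lambda}{\sigma}\,z=\lambda\quad\text{on } I:=\{0<\sigma<y-\psi\},\qquad z=0\quad\text{on }\Omega\setminus I .
\end{equation}
Thresholds are a familiar tool for estimating active sets, see \cite{FFK}. The weight $\lambda/\sigma$ is suggested by randomized rules for the rent-or-buy problem, cf.\ \cite{KMMO}: someone who pays rent at the rate $\lambda$ and can buy at the price $\sigma$ loses only a constant factor by buying at the rate $\lambda/\sigma$. The proofs do not use this interpretation.

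\subsection{Properties of the step}

Since $\lambda$ is a measure, \eqref{eq:strong} is a relaxed Dirichlet problem in the sense of \cite{DMM}. Problems of this kind also describe generalized derivatives of $S$, see \cite{RW}. We introduce
\[
W:=\Bigl\{v\in V\Bigm| v=0\text{ q.e.\ on }\Omega\setminus I,\ \int_I \frac{v^2}{\sigma}\dd\lambda<\infty\Bigr\}.
\]
By (V2) and (V3), this is a Hilbert space with the squared norm $\norm v^2+\int_I v^2/\sigma\dd\lambda$. Observe that $v\in V$ belongs to $W$ whenever $|v|\le|w|$ for some $w\in W$. By the Lax--Milgram theorem, there is a unique $z\in W$ with $\dual{Az}v+\int_I zv/\sigma\dd\lambda=\dual\lambda v$ for all $v\in W$. Equivalently,
\begin{equation}\label{eq:step}
\forall v\in W\colon\qquad \dual{Az}{v}=\int_I\Bigl(1-\frac z\sigma\Bigr)v\dd\lambda .
\end{equation}
We call $z$ the \emph{step associated with $(y,\sigma)$}. In $\R^n$, it is found from one linear system with the matrix $A_{II}+\operatorname{diag}(\lambda_i/\sigma_i)_{i\in I}$.

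We first show that no damping is necessary.

\begin{lemma}\label{lem:feasible}
Let $y$ be admissible, and let $\sigma\in V$ satisfy $A\sigma\ge0$. Then the associated step satisfies $0\le z\le\sigma$, and $y-z$ is admissible.
\end{lemma}
\begin{proof}
For $\zeta:=-z$, we have $\zeta^+\in W$, and $1-z/\sigma>0$ on $I\cap\{\zeta>0\}$. Hence, \eqref{eq:step} yields $\dual{A\zeta}{\zeta^+}\le0$, and $z\ge0$ follows from Lemma~\ref{lem:comparison}.

Next, let $\zeta:=z-\sigma$. Since $\sigma\ge0$, we have $0\le\zeta^+\le z$ and thus $\zeta^+\in W$. From $A\sigma\ge0$, we get
\[
\dual{A\zeta}{\zeta^+}\le\dual{Az}{\zeta^+}=\int_I\Bigl(1-\frac z\sigma\Bigr)\zeta^+\dd\lambda\le0 .
\]
Therefore, $z\le\sigma$. As $\sigma<y-\psi$ on $I$ and $z=0$ elsewhere, this gives $y-z\ge\psi$.

It remains to prove $Az\le\lambda$ in $V^*$, for which we use a standard truncation argument. Fix $v\in V$ with $v\ge0$ as well as $t>0$, and set $\zeta:=v-tz$. Then $v=\min(v,tz)+\zeta^+$. The first summand lies in $W$, so \eqref{eq:step} and $z\ge0$ imply
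\[
\dual{Az}{\min(v,tz)}\le\dual\lambda v .
\]
For the second summand, Lemma~\ref{lem:comparison}(a) gives
\[
t\dual{Az}{\zeta^+}=\dual{Av}{\zeta^+}-\dual{A\zeta}{\zeta^+}\le\norm{Av}_{V^*}\norm{\zeta^+}-\alpha\norm{\zeta^+}^2\le\frac{\norm{Av}_{V^*}^2}{4\alpha}.
\]
Consequently, $\dual{Az}v\le\dual\lambda v+\norm{Av}_{V^*}^2/(4\alpha t)$. Letting $t\to\infty$ completes the proof.
\end{proof}

The next lemma is the core of the paper. Wherever the error exceeds the threshold, the step removes at least half of the excess.

\begin{lemma}\label{lem:contraction}
In the situation of Lemma~\ref{lem:feasible}, suppose that $e:=y-\bar y\le2\sigma$. Then $z\ge\frac12(e-\sigma)$, and
\[
0\le (y-z)-\bar y\le\tfrac32\,\sigma .
\]
\end{lemma}
\begin{proof}
Set $\zeta:=\frac12(e-\sigma)-z$. On $\Omega\setminus I$, we have $\sigma=0$ or $y-\psi\le\sigma$. In both cases $e\le\sigma$, due to $e\le2\sigma$ and $\bar y\ge\psi$, respectively. Thus, $\zeta^+$ vanishes on $\Omega\setminus I$. Moreover, $0\le\zeta^+\le\sigma/2$ yields $\int_I(\zeta^+)^2/\sigma\dd\lambda\le\dual\lambda\sigma/4<\infty$. Hence, $\zeta^+\in W$.

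Using $Ae=\lambda-\bar\lambda\le\lambda$, $A\sigma\ge0$, and \eqref{eq:step}, we obtain
\[
\dual{A\zeta}{\zeta^+}\le\frac12\dual{\lambda}{\zeta^+}-\dual{Az}{\zeta^+}=\int_I\Bigl(\frac z\sigma-\frac12\Bigr)\zeta^+\dd\lambda .
\]
On $\{\zeta>0\}$, it holds that $z<\frac12(e-\sigma)\le\frac12\sigma$. The integral is therefore nonpositive, and Lemma~\ref{lem:comparison}(a) shows $\zeta\le0$. It follows that $e-z\le\frac12(e+\sigma)\le\frac32\sigma$. Finally, $y-z\ge\bar y$ because $y-z$ is admissible.
\end{proof}

\section{Global linear convergence}\label{sec:conv}

Lemma~\ref{lem:contraction} tells us how to update the threshold.

\begin{algo}\label{alg}
Let an admissible $y_0$ be given. Set $\lambda_0:=Ay_0-f$ and $\varphi:=A^{-1}\lambda_0$. For $k=0,1,\dots$:
\begin{enumerate}[label=\arabic*.]
\item Set $\sigma_k:=\frac12(3/4)^k\varphi$.
\item Compute the step $z_k$ associated with $(y_k,\sigma_k)$ from \eqref{eq:step}.
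\item Set $y_{k+1}:=y_k-z_k$ and $\lambda_{k+1}:=\lambda_k-Az_k$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg} is well defined. Its iterates are admissible and nonincreasing, and for all $k\ge0$,
\begin{align}
0\le y_k-\bar y&\le(3/4)^k\,\varphi,\label{eq:pointwise}\\
\norm{y_k-\bar y}&\le\frac{\norm A}{\alpha}\,(3/4)^{k/2}\,\norm\varphi .\label{eq:energy}
\end{align}
In particular, $\lambda_k\to\bar\lambda$ in $V^*$ at the rate $(3/4)^{k/2}$. If $A$ is symmetric and $\norm v^2=\dual{Av}v$, the factor $\norm A/\alpha$ can be replaced by $1$.
\end{theorem}
\begin{proof}
We have $A\sigma_k\ge0$ since $A\varphi=\lambda_0\ge0$. Further, $y_0-\bar y=\varphi-A^{-1}\bar\lambda\le\varphi=2\sigma_0$. Suppose that $y_k$ is admissible with $y_k-\bar y\le2\sigma_k$. By Lemmas~\ref{lem:feasible} and~\ref{lem:contraction}, $y_{k+1}\le y_k$ is admissible and $y_{k+1}-\bar y\le\frac32\sigma_k=2\sigma_{k+1}$. Induction yields \eqref{eq:pointwise}.

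Since $\lambda_k$, $\bar\lambda$, and $y_k-\bar y$ are nonnegative, we infer
\begin{equation}\label{eq:aux}
\alpha\norm{y_k-\bar y}^2\le\dual{\lambda_k-\bar\lambda}{y_k-\bar y}\le(3/4)^k\dual{\lambda_k}{\varphi}.
\end{equation}
The function $g_k:=A^{-1}\lambda_k=\varphi-(y_0-y_k)$ satisfies $g_k\le\varphi$. Therefore,
\[
\alpha\norm{g_k}^2\le\dual{\lambda_k}{g_k}\le\dual{\lambda_k}{\varphi}\le\norm A\norm{g_k}\norm\varphi .
\]
This gives $\norm{g_k}\le\norm A\norm\varphi/\alpha$ and then $\dual{\lambda_k}\varphi\le\norm A^2\norm\varphi^2/\alpha$. Inserting the last bound into \eqref{eq:aux} proves \eqref{eq:energy}. The remaining claims are immediate.
\end{proof}

Note that \eqref{eq:pointwise} is a computable enclosure of $\bar y$, so it also provides a stopping criterion.

\begin{remark}\label{rem:start}
For the usual data, $y_0$ and $\varphi$ cost two linear solves. If $v\in K$ and $\lambda_0\in V^*$ satisfy $\lambda_0\ge0$ and $\lambda_0\ge Av-f$, then $y_0:=A^{-1}(f+\lambda_0)\ge v$ is admissible. One can take $\lambda_0:=(Av-f)^+$ in $\R^n$, and also in $H_0^1(\Omega)$ whenever $Av-f\in L^2(\Omega)$.

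For $A=-\Delta$ on a bounded domain, a large constant $\lambda_0$ works if $\psi-A^{-1}f$ is bounded above and nonpositive outside a compact subset of $\Omega$. The reason is that $A^{-1}1$ has a positive lower bound on compact subsets. This covers thin and discontinuous obstacles. Completely arbitrary data are treated in Lemma~\ref{lem:start}.
\end{remark}

\section{Optimality of linear convergence}\label{sec:lower}

One may hope that a better reformulation of \eqref{eq:CS} leads to superlinear convergence. We rule this out for a large class of methods. Let $V=\R^n$ and $\psi=0$, and let $A$ be symmetric.

\begin{definition}\label{def:componentwise}
A \emph{componentwise method} maintains a finite list of vectors in $\R^n$, which initially consists of $f$ and the starting vectors. Two indices are \emph{indistinguishable} if each vector of the current list has the same entry at both. Let $\mathcal D$ be the set of diagonal matrices whose diagonal entries agree at indistinguishable indices, and let $\mathcal A$ be the algebra generated by $A$ and $\mathcal D$. In one \emph{round}, the method appends finitely many vectors $M\one$ with $M\in\mathcal A$ to the list. After each round, it may output any vector whose entries agree at indistinguishable indices.
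\end{definition}

The choice of the matrices $M$ may depend on the entire problem, so arbitrary line searches and parameter updates are allowed. By the Cayley--Hamilton theorem, the inverse of an invertible block matrix with blocks in $\mathcal A$ again has blocks in $\mathcal A$. Hence, one round can solve any such system whose right-hand sides are of the form $M\one$ with $M\in\mathcal A$. The definition thus covers semismooth and smoothing Newton methods for arbitrary componentwise reformulations, Levenberg--Marquardt and interior point methods, and Algorithm~\ref{alg}. It does not cover methods which use further information on the indices, such as a mesh hierarchy.

\begin{theorem}\label{thm:lower}
For each $k\ge1$, there are a symmetric M-matrix $A$ of order $n\le 2^{k+3}$ and a vector $f$ with the following properties.
\begin{enumerate}
\item The spectrum of $A$ lies in $[1,9]$, $\norm{A^{-1}}_\infty\le1$, and $\norm f_\infty\le5$. The solution $\bar y$ is strictly complementary with $\norm{\bar y}_\infty=1$.
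\item Every output $y$ which a componentwise method with zero starting vectors produces within $k$ rounds satisfies $\norm{y-\bar y}_\infty\ge\frac12 36^{-k}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We arrange the parity gadgets of Cai, F\"urer, and Immerman \cite{CFI} along a complete binary tree, whose leaves have height $0$ and whose root has height $k$. Every tree vertex $x$ owns a \emph{pair} of indices $(x,a)$, $a\in\{0,1\}$. If $x$ has children $x'$ and $x''$, it also owns a \emph{quadruple} of indices $(x,a,b)$, $a,b\in\{0,1\}$. We join $(x,a,b)$ by an edge to each of
\[
(x',a),\qquad (x'',b),\qquad (x,\,a+b\bmod 2).
\]
Let $B$ be the adjacency matrix of this graph, and set $A:=5\operatorname{Id}-B$. There are $2^{k+3}-6$ indices, and all degrees are at most $4$. This gives the asserted properties of $A$.

\emph{Step 1: The data.} For $x$ of height $j$, set $\bar y_{(x,0)}:=36^{-j}$ and, if $j\ge1$, $\bar y_{(x,0,0)}:=6\cdot36^{-j}$. All other entries of $\bar y$ are zero. For $j\ge1$ and $t:=36^{-j}$, we compute
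\begin{gather*}
(A\bar y)_{(x,0)}\le-t,\qquad (A\bar y)_{(x,1)}=0,\\
(A\bar y)_{(x,0,0)}=-43t,\qquad (A\bar y)_{(x,0,1)}=(A\bar y)_{(x,1,0)}=-36t,\qquad (A\bar y)_{(x,1,1)}=-t .
\end{gather*}
For such $x$, let $f$ equal $(A\bar y)_{(x,0)}$ on the whole pair and $(A\bar y)_{(x,0,0)}$ on the whole quadruple. For a leaf $x$, we have $(A\bar y)_{(x,0)}=29/6$ and $(A\bar y)_{(x,1)}=0$, and we set $f_{(x,0)}:=29/6$ and $f_{(x,1)}:=-1$. Then $A\bar y-f$ vanishes where $\bar y>0$ and is positive elsewhere. This proves (a).

\emph{Step 2: Invariant subspaces.} For $x$ of height at least $1$, we define three vectors, each extended by zero:
\begin{itemize}
\item $p_x$ equals $(-1)^a$ at $(x,a)$;
\item $q_x$ equals $(-1)^{a+b}$ at $(x,a,b)$;
\item $r_x$ equals $(-1)^c$ on the quadruple of the parent of $x$, where $c$ is the bit which belongs to the child $x$. For the root, $r_x:=0$.
\end{itemize}
The definition of the edges yields $Bp_x=q_x+r_x$ and $Bq_x=2p_x$, as well as $Br_x=2p_x$ unless $x$ is the root. Indeed, at the indices of every other adjacent pair, the two contributions of $q_x$ or $r_x$ cancel. Thus, $U_x:=\operatorname{span}\{p_x,q_x,r_x\}$ is invariant under $A$. Clearly, $\one\perp U_x$.

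\emph{Step 3: Induction over the rounds.} We claim that before round $m\in\{1,\dots,k\}$, all vectors of the list are constant on each pair and each quadruple of height at least $m$. For $m=1$, this holds by the choice of $f$.

Suppose that it holds for some $m$, and let $x$ have height at least $m$. Then $p_x$, $q_x$, and $r_x$ are mapped to multiples of themselves by each matrix in $\mathcal D$. Hence, $U_x$ is invariant under $\mathcal A$. Since $\mathcal A$ is closed under transposition, $M\one\perp U_x$ for all $M\in\mathcal A$. A vector is constant on the pair of $x$ if it is orthogonal to $p_x$. It is constant on the quadruple of $x$ if it is orthogonal to $q_x$, $r_{x'}$, and $r_{x''}$. So the vectors appended in round $m$ are constant on all pairs of height at least $m$ and on all quadruples of height at least $m+1$. The claim follows.

The argument also shows that the two indices in the pair of the root are still indistinguishable after round $k$. The entries of $\bar y$ at these indices differ by $36^{-k}$, which proves (b).
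\end{proof}

Consider all problems with $\psi=0$, $\norm f_\infty\le5$, and a symmetric M-matrix with $\norm{A^{-1}}_\infty\le1$. The choice $\lambda_0=f^-$ gives $\norm\varphi_\infty\le5$, and the initialization takes one round. By Theorems~\ref{thm:main} and~\ref{thm:lower}, the best worst-case error after $k$ rounds lies between $\frac12 36^{-k}$ and $5\,(3/4)^{k-1}$. Thus, $\Theta(\log(1/\eps))$ rounds are necessary and sufficient for accuracy $\eps$.

We now return to the question from \cite{HMW} and consider the control problem
\begin{equation}\label{eq:MPCC}\tag{MPCC}
\min_{y,u,\xi\in\ell^2}\ \tfrac12\norm u^2\qquad\text{s.t.}\qquad Ay-u-\xi=f,\qquad 0\le y\perp\xi\ge0 .
\end{equation}
Its unique minimizer is $(\bar y,0,\bar\lambda)$, which is M-stationary with zero multipliers. Suppose that $A$ is symmetric with spectrum in $[1,9]$. The map $(y,u,\xi)\mapsto(Ay-u-\xi,y,\xi)$ is an isomorphism, so MPCC-LICQ holds. Every direction occurring in MPCC-SSOC satisfies $\delta u=A\,\delta y-\delta\xi$ and $\delta y_i\,\delta\xi_i=0$ for all $i$. This implies $\norm{\delta y}\le\norm{\delta u}$ and $\norm{\delta\xi}\le10\norm{\delta u}$, so the Hessian of the Lagrangian is even coercive on these directions. Hence, the assumptions of \cite[Theorem~4.2]{HMW} hold in a uniform form. Nevertheless, its conclusion fails.

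\begin{corollary}\label{cor:mpcc}
There are a symmetric block diagonal operator $A$ on $\ell^2$, with spectrum in $[1,9]$ and satisfying \eqref{eq:A}, and some $f\in\ell^2$ with the following property. Every neighborhood of the primal-dual solution of \eqref{eq:MPCC} contains a starting point from which the outputs $y^k$ of any method that is componentwise on each block satisfy
\[
\norm{y^k-\bar y}\ge\tfrac12\,72^{-k}
\]
after $k$ rounds, for all large $k$. In particular, the Newton method of \cite{HMW} does not converge superlinearly from these points. The same is true for every other componentwise reformulation of the M-stationarity system.
\end{corollary}
\begin{proof}
Let the $k$th block consist of the matrix from Theorem~\ref{thm:lower} and of $2^{-k}$ times the associated right-hand side. Then $\norm f^2\le\sum_k25\cdot2^{k+3}4^{-k}<\infty$, and the solution on the $k$th block is scaled by $2^{-k}$. Take the starting point which agrees with the primal-dual solution on the first $m$ blocks and vanishes on the others. It tends to that solution as $m\to\infty$. For $k>m$, the estimate follows by applying Theorem~\ref{thm:lower} to the $k$th block.

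For a componentwise reformulation of the M-stationarity system, the Newton equation decouples along the blocks. On each of them, it is composed of $A$ and of diagonal matrices which are determined index by index from the current iterate. Each well-defined Newton step is therefore one round.
\end{proof}

This result does not exclude faster convergence for particular operators and data, for instance in the presence of a smooth free boundary.

\section{Convergence beyond the maximum principle}\label{sec:beyond}

We now use $A$ as a preconditioner for problems without a maximum principle. In this section, $A$ is symmetric, $\norm v^2=\dual{Av}v$, and
\begin{equation}\label{eq:markov}
\norm{T\circ v}\le\norm v\qquad\text{for all $v\in V$ and all $1$-Lipschitz $T\colon\R\to\R$ with $T(0)=0$.}
\end{equation}
This holds for $-\Delta$ on $H_0^1(\Omega)$ with bounded $\Omega$, and for symmetric diagonally dominant nonsingular M-matrices. A \emph{round} now means the solution of finitely many mutually independent linear equations.

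We need starting points for arbitrary data. The construction follows the proof of Maz'ya's capacitary inequality, see \cite{Mazya}.

\begin{lemma}\label{lem:start}
Let $f\in V^*$, $v\in K$, $h:=v-A^{-1}f$, and $\eta>0$ be given. In one round, we can compute $\tilde f\in V^*$ and a point $y_0$ which is admissible for the right-hand side $\tilde f$, such that
\[
\norm{\tilde f-f}_{V^*}\le\eta,\qquad \norm{y_0-A^{-1}\tilde f}\le7\norm h .
\]
\end{lemma}
\begin{proof}
The functions $h^N:=\min((h-2^{-N})^+,2^N)$ converge to $h^+$ in the underlying $L^2$-space, and $\norm{h^N}\le\norm{h^+}$ by \eqref{eq:markov}. Hence, they converge weakly and then strongly in $V$. Fix $N$ with $\norm{h^+-h^N}\le\eta$.

For $|j|\le N$, let $E_j:=\{h>2^j\}$ and $h_j:=\min((h-2^{j-1})^+,2^{j-1})$. By \eqref{eq:markov}, every signed sum $\sum_j\pm h_j$ has norm at most $\norm h$. Averaging the squares over all signs gives $\sum_j\norm{h_j}^2\le\norm h^2$.

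Let $u_j$ be the element of least norm with $u_j=1$ on $E_j$. These are independent linear Dirichlet problems, and comparison with $2^{1-j}h_j$ gives $\norm{u_j}\le2^{1-j}\norm{h_j}$. By \eqref{eq:markov}, $u_j$ also has least norm among all $u$ with $u\ge1$ on $E_j$. Thus, $Au_j\ge0$ and $u_j\ge0$. For $i\le j$, the difference $u_i-u_j$ vanishes on $E_j$, so that $\dual{Au_j}{u_i}=\norm{u_j}^2$. Consequently, $\varphi:=\sum_j2^{j+1}u_j$ satisfies $A\varphi\ge0$, $\varphi\ge h^N$, and
\[
\norm\varphi^2=\sum_j2^{j+2}\Bigl(2^j+2\sum_{i<j}2^i\Bigr)\norm{u_j}^2\le12\sum_j4^j\norm{u_j}^2\le48\norm h^2 .
\]
Set $\tilde f:=f+A(h^+-h^N)$ and $y_0:=A^{-1}\tilde f+\varphi$. Then $Ay_0-\tilde f\ge0$ and $y_0=v+h^-+\varphi-h^N\ge v\ge\psi$.
\end{proof}

\begin{theorem}\label{thm:monotone}
Let $F\colon V\to V^*$ be strongly monotone with modulus $\gamma>0$ and Lipschitz continuous with constant $\Gamma$, and set $\kappa:=\Gamma/\gamma$. Let $\hat y\in K$ satisfy $\dual{F(\hat y)}{v-\hat y}\ge0$ for all $v\in K$. Given $v_0\in K$ and $\eps\in(0,\frac12)$, a point $v\in K$ with
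\[
\norm{v-\hat y}\le\eps R,\qquad R:=\norm{F(v_0)}_{V^*}/\gamma,
\]
can be computed with $\OO(\kappa^2\log(1/\eps))$ evaluations of $F$ and $\OO(\kappa^2\log(1/\eps)\log(\kappa/\eps))$ rounds. The implied constants are absolute.
\end{theorem}
\begin{proof}
Strong monotonicity gives $\gamma\norm{v_0-\hat y}^2\le\dual{F(v_0)}{v_0-\hat y}$, so $\norm{v_0-\hat y}\le R$. We may assume $R>0$. Set $\tau:=\gamma/\Gamma^2$ and $q:=(1-\kappa^{-2})^{1/2}$. The map $v\mapsto v-\tau A^{-1}F(v)$ is a $q$-contraction, and $S$ is $1$-Lipschitz. Hence, $P(v):=S(Av-\tau F(v))$ is a $q$-contraction, and its fixed point is $\hat y$.

Let $\eta:=(1-q)\eps R/4$, and suppose that $v_j\in K$ satisfies
\begin{equation}\label{eq:outer}
\norm{v_j-\hat y}\le(q^j+\eps/2)R .
\end{equation}
For $f:=Av_j-\tau F(v_j)$, one linear solve yields $h:=v_j-A^{-1}f=\tau A^{-1}F(v_j)$. Since $\norm{v_j-v_0}\le3R$, we have $\norm h\le\tau(\gamma+3\Gamma)R\le4R$. We apply Lemma~\ref{lem:start} and perform $m$ steps of Algorithm~\ref{alg} for $\tilde f$, where $28R\,(3/4)^{m/2}\le\eta$. By \eqref{eq:energy}, the result $v_{j+1}\in K$ satisfies $\norm{v_{j+1}-P(v_j)}\le2\eta$. This proves \eqref{eq:outer} for $j+1$.

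Because $1-q\ge1/(2\kappa^2)$, we can take $m=\OO(\log(\kappa/\eps))$, and $\lceil2\kappa^2\log(2/\eps)\rceil$ outer steps suffice.
\end{proof}

The theorem applies to uniformly monotone quasilinear operators of linear growth. Taking several copies of $\Omega$ and using Korn's inequality, it also applies to the Signorini problem of linear elasticity with a flat contact boundary and a clamped boundary part.

\begin{remark}
The number of independent equations in Lemma~\ref{lem:start} depends on the data. In $\R^n$, one can use $\lambda_0:=(Ah)^+$ from Remark~\ref{rem:start} instead, for which $\norm\varphi\le\operatorname{cond}(A)^{1/2}\norm h$. The total number of individual linear systems is then $\OO(\kappa^2\log(1/\eps)\log(\kappa\operatorname{cond}(A)/\eps))$.
\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Linear complementarity problems with M-matrices}

Let $V=\R^n$. By \eqref{eq:pointwise}, the set $\{y_k-\psi\le(3/4)^k\varphi\}$ equals the active set $\{\bar y=\psi\}$ as soon as $(3/4)^k\varphi_i<\bar y_i-\psi_i$ for all inactive indices $i$. One further linear system then yields $\bar y$ exactly, whether or not strict complementarity holds.

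The method also tolerates inexact solves. We call a symmetric diagonally dominant nonsingular M-matrix an \emph{SDDM matrix}. Consider a linear system with such a matrix of order $n$, with $m$ nonzero entries and condition number at most $c$. Peng and Spielman \cite{PS} gave a randomized parallel algorithm which solves it to relative accuracy $\eta$ in the energy norm, with work $m\operatorname{polylog}(nc/\eta)$ and depth $\operatorname{polylog}(nc/\eta)$. We obtain bounds of the same form for the complementarity problem. For graph Laplacians, the work and depth bounds in \cite{Vladu} carry an additional factor $n^{1/3}$.

\begin{corollary}
Let $A$ be an SDDM matrix of order $n$ with $m$ nonzero entries and spectrum in $[1,c]$. Let $\psi=0$, $\norm f_\infty\le1$, and $\eps\in(0,\frac12)$. Then a randomized algorithm computes $y$ with $\norm{y-\bar y}_\infty\le\eps$ with work $m\operatorname{polylog}(nc/\eps)$ and depth $\operatorname{polylog}(nc/\eps)$.
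\end{corollary}
\begin{proof}
One inexact solve gives a vector $\varphi$ with $\one\le A\varphi\le2\cdot\one$. The point $y_0:=\varphi$ is admissible, and $y_0-\bar y\le\varphi$. Let $\delta_k:=(4/5)^k$, and suppose that $y_k$ is admissible with $y_k-\bar y\le\delta_k\varphi$. Let $z$ be the step associated with $(y_k,\delta_k\varphi/2)$. We compute $\tilde z$ with $\norm{A(\tilde z-z)}_\infty\le\delta_k/40$ and set
\[
y_{k+1}:=y_k-\tilde z+\delta_k\varphi/40 .
\]
The vector $r:=y_{k+1}-(y_k-z)$ satisfies $0\le Ar\le\delta_kA\varphi/20$, and hence $0\le r\le\delta_k\varphi/20$. By Lemmas~\ref{lem:feasible} and~\ref{lem:contraction}, $y_{k+1}$ is admissible and $y_{k+1}-\bar y\le(\frac34+\frac1{20})\delta_k\varphi=\delta_{k+1}\varphi$.

We have $1/c\le\varphi_i\le2\sqrt n$ and $0\le y_k\le2\varphi$. Thus, $\OO(\log(n/\eps))$ steps suffice, and the entries of $Ay_k-f$ and the diagonal weights in \eqref{eq:strong} are bounded by a polynomial in $nc/\eps$. Each step therefore involves an SDDM matrix whose condition number is polynomial in $nc/\eps$, and an inverse polynomial accuracy is enough. The result of \cite{PS} yields the claim.
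\end{proof}

\subsection{Optimal control of the obstacle problem}

The implicit programming approach to MPCCs, see \cite{OKZ}, eliminates the state and needs values and generalized derivatives of $S$. Algorithm~\ref{alg} supplies both approximately, with guaranteed bounds.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, assume $\varphi>0$ q.e. Set $\delta:=(3/4)^k$, $C:=\{y_k-\psi\le2\delta\varphi\}$, and $V_C:=\{v\in V\mid v=0\text{ on }C\}$. For $b\in V^*$, define $Lb\in V_C$ by $\dual{ALb}v=\dual bv$ for all $v\in V_C$. Then
\[
S(f)\le y_k\qquad\text{and}\qquad S(f+b)\ge y_k+Lb-3\delta\varphi\quad\forall b\in V^* .
\]
\end{corollary}
\begin{proof}
By \eqref{eq:pointwise}, $\bar y-\psi>\delta\varphi$ outside $C$. For $v\in V_C$ with $v\ge0$ and $t>0$, we thus have $\bar y-(\delta/t)\min(v,t\varphi)\in K$, and \eqref{eq:VI} gives $\dual{\bar\lambda}{\min(v,t\varphi)}=0$. Monotone convergence yields $\dual{\bar\lambda}v=0$.

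Now set $\zeta:=\bar y+Lb-2\delta\varphi-S(f+b)$. On $C$, we have $\bar y-2\delta\varphi\le\psi\le S(f+b)$, so $\zeta^+\in V_C$. From $A\varphi\ge0$ and $AS(f+b)\ge f+b$, we obtain $\dual{A\zeta}{\zeta^+}\le\dual{\bar\lambda}{\zeta^+}=0$. Hence, $\zeta\le0$, and \eqref{eq:pointwise} completes the proof.
\end{proof}

For instance, let $g\in V^*$ be nonnegative. Then the adjoint state $L^*g$, which costs one more linear solve, is a $3\delta\dual g\varphi$-subgradient of $\dual g{S(\cdot)}$ at $f$. No assumption on the biactive set is involved.

\section{Conclusion and outlook}\label{sec:concl}

Under a maximum principle, a complementarity system can be solved to accuracy $\eps$ by $\OO(\log(1/\eps))$ linear equations, in function space and uniformly over all discretizations which preserve that principle (Theorem~\ref{thm:main}). Componentwise methods cannot improve this order (Theorem~\ref{thm:lower}), and MPCC-LICQ and MPCC-SSOC do not imply their superlinear convergence in Hilbert spaces (Corollary~\ref{cor:mpcc}).

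Several questions remain. The best possible rate lies between $1/36$ and $3/4$, and we have not studied the practical performance of Algorithm~\ref{alg}. We do not know whether the second logarithm in Theorem~\ref{thm:monotone} can be removed, or whether a universal linear rate is possible for two obstacles. Finally, it is open under which second-order conditions the M-stationarity system of a control problem governed by \eqref{eq:CS} can be solved at a mesh-independent linear rate.

\end{document}
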